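# The Borodin–Kostochka conjecture holds for maximum degree at least 25

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with maximum degree $\Delta\ge 25$ satisfies $\chi\le\max\{\omega,\Delta-1\}$. Borodin and Kostochka conjectured this for $\Delta\ge 9$, and it was previously known for $\Delta\ge 750$. Consequently, for $\Delta\ge25$, Rabern's theorem on critical graphs with small high-vertex cliques holds with no hypothesis on the high vertices. The proof is deterministic and uses no computer calculation.

## 1. Introduction

Graphs are finite and simple unless stated otherwise. A graph is *critical* if deleting any vertex lowers its chromatic number. Let $\mathcal H(G)$ be the subgraph of $G$ induced by the vertices of degree at least $\chi(G)$.

Extending work of Kierstead and Kostochka [6], Rabern [13] proved that $K_{\chi(G)}$ is the only critical graph $G$ with $\chi\ge\Delta\ge6$ and $\omega(\mathcal H(G))\le\lfloor\Delta/2\rfloor-2$. Kostochka, Rabern and Stiebitz [8] weakened the last hypothesis for odd $\Delta$. Cranston and Rabern [5] showed that $\omega(\mathcal H(G))\le\Delta-6$ suffices. They also showed that $\chi\ge\Delta\ge13$ forces $\omega\ge\Delta-3$.

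The Borodin–Kostochka conjecture [1] says that for $\Delta\ge9$ no hypothesis on $\mathcal H(G)$ is needed. Reed [14] proved it for $\Delta\ge10^{14}$. In 2026, Liu, Sun, Wang and Zeng [10] lowered the threshold to $5.3\cdot10^6$, and Chen [3] lowered it to $750$ by a computer-assisted probabilistic argument. To my knowledge, $750$ is the best previous threshold. We lower it to $25$.

**Theorem 1.** *Every graph $G$ with $\Delta(G)\ge25$ satisfies $\chi(G)\le\max\{\omega(G),\Delta(G)-1\}$.*

**Corollary 2.** *$K_{\chi(G)}$ is the only critical graph $G$ with $\chi(G)\ge\Delta(G)\ge25$.*

The cases $9\le\Delta\le24$ of the conjecture are not settled here.

It suffices to treat $\Delta=25$. We split the vertices into two sides and color each side with 12 colors. Choosing an extremal partition and then moving vertices goes back to Lovász [11], Catlin [2] and Mozhan [12], and is also the method of [5, 13]. We use a different potential, based on the union of five graphic matroids. It lets us arrange that, in any 13-chromatic critical subgraph of a side, the vertices of degree 13 form nearly a disjoint union of cliques. A reducibility argument then shows that the vertices of degree 12 form many components. This contradicts known bounds for critical graphs.

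## 2. Results used

Let $\mathcal C_k$ be the class of critical graphs with $\chi=\Delta=k>\omega$.

**(R1)** (Kostochka, Catlin; see [4].) If $k\ge5$ and $\mathcal C_k=\emptyset$, then $\mathcal C_{k+1}=\emptyset$.

**(R2)** (Cranston and Rabern [4].) Let $k\ge9$, and let $G\in\mathcal C_k$ have the fewest vertices and, subject to this, the most edges. In the terminology of [4], such a graph is a $k$-mule. Then:

* (a) no triangle of $G$ has $k-3$ common neighbors;
* (b) if the join $K_4\vee B$ is an induced subgraph of $G$, then $\omega(B)\ge|B|-1$, or $B$ is $\overline{K_3}$ or $K_{1,3}$.

Part (a) is the main result of [4], the exclusion of $K_3\vee\overline{K_{k-3}}$ from mules. Part (b) follows from the classification there of $d_1$-choosable joins.

**(R3)** (Cranston and Rabern [5].) If $\chi\ge\Delta>\omega$, then there is a clique of $\Delta-5$ vertices, all of degree $\Delta$.

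**(R4)** (Kostochka and Yancey [9].) Let $k\ge6$, and let $H$ be a $k$-chromatic graph whose proper subgraphs are all $(k-1)$-colorable. If $H$ is not a $k$-Ore graph, then
$$2(k-1)|E(H)|\ge(k+1)(k-2)|V(H)|-(k^2-5k+2).$$
We only need one property of $k$-Ore graphs, which is immediate from their definition. In each one other than $K_k$, the two identified vertices of the last composition have degree sum at least $3k-5$. So $K_{13}$ is the only 13-Ore graph with maximum degree at most 13.

**(R5)** (Kierstead and Rabern [7].) Let $H$ be a nonempty graph and let $f:V(H)\to\mathbb N$ satisfy $f(v)\le d_H(v)+1$. Suppose some independent set is incident with at least $\sum_v(d_H(v)+1-f(v))$ edges. Then some nonempty induced subgraph $H'$ is colorable from any lists of sizes $f(v)-d_H(v)+d_{H'}(v)$.

We also use Brooks' theorem, Hall's theorem, the matroid union theorem, and the fact that a $k$-chromatic critical graph is $(k-1)$-edge-connected.

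Call a graph *packed* if it has five edge-disjoint spanning trees. By the Nash-Williams–Tutte theorem, a graph is packed if every partition of its vertices into $m\ge2$ parts has at least $5(m-1)$ crossing edges. In particular, cliques on at least 10 vertices are packed.

By Brooks' theorem, a counterexample to Theorem 1 contains a member of $\mathcal C_k$ for some $k\ge25$. By (R1), it suffices to prove $\mathcal C_{25}=\emptyset$. **From now on, suppose that $G\in\mathcal C_{25}$ is chosen as in (R2).**

## 3. Large cliques

A *large clique* is a clique with exactly 13 vertices. A vertex $w$ is *linked* if there are large cliques $Q,Q'$ with $Q\cap Q'=\{w\}$, and *unlinked* otherwise. A linked vertex has at most one neighbor outside $Q\cup Q'$.

**Lemma 3.**

* (a) *If cliques $M,M'$ share at least four vertices, then $M\cup M'$ contains a clique of size at least $|M\cup M'|-1$ that contains $M\cap M'$.*
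* (b) *No linked vertex lies in a clique of size 17.*
* (c) *If $Q,C$ are large cliques with $|Q\cap C|\ge4$ and $|Q\setminus C|\ge5$, then $Q$ contains at most one linked vertex, and $Q\cap C$ contains none.*

*Proof.* (a) The set $M\cup M'$ contains no three independent vertices. By (R2b), either it is a clique or some vertex lies in all its non-edges. Such a vertex is not in $M\cap M'$.

(b) Let $Q\cap Q'=\{w\}$ with $Q,Q'$ large. Let $M$ be a largest clique containing $w$, and suppose $|M|\ge17$. At most 13 neighbors of $w$ lie outside $Q$, so $|M\cap Q|\ge4$. By (a) and the choice of $M$, we have $|Q\setminus M|\le1$. Likewise $|Q'\setminus M|\le1$. Hence $|M|\in\{23,24\}$.

If $|M|=24$, some vertex of $Q\cup Q'$ lies outside $M$ and has at least 12 neighbors in $M$. Any three of these neighbors have at least 22 common neighbors, contrary to (R2a).

So $M=(Q\cup Q')\setminus\{p,p'\}$ with $p\in Q$ and $p'\in Q'$. By maximality, $p$ has a non-neighbor $u\in M\setminus Q$, and $p'$ has a non-neighbor $u'\in M\setminus Q'$. Color $G-(Q\cup Q')$ with 24 colors. Each of $p,p'$ has at most 13 colored neighbors, and each of $u,u'$ has at most two. So we can give $p,u$ a common color, and then give $p',u'$ a common color.

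Choose $w'\in Q\setminus\{w,p,u'\}$. Greedily color the remaining vertices of $M\setminus\{w,w'\}$; each has the two uncolored neighbors $w,w'$. Then color $w'$, which sees a repeated color. Finally color $w$, which sees two repeated colors. This 24-colors $G$, a contradiction.

(c) Since $|Q\cup C|\ge18$, this follows from (a) and (b). ∎

## 4. Optimal partitions

For a loopless multigraph $J$, let $\mu(J)$ be $|E(J)|$ minus the maximum number of edges in a union of five forests of $J$. This is the nullity in the union of five copies of the graphic matroid. *Circuit* refers to this matroid. We need three standard properties.

**(N1)** Adding a vertex of degree $d$ raises $\mu$ by at most $\max\{0,d-5\}$, since we can put up to five of its edges into distinct forests. In particular, a circuit has at least six edges at each of its vertices.

**(N2)** The increase in $\mu$ caused by adding a given set of new edges is at least as large in a graph as in any subgraph. This is submodularity of the rank.

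**(N3)** If $J[S]$ is packed, then $\mu(J)=\mu(J[S])+\mu(J/S)$. Here $J/S$ is formed by deleting the edges inside $S$ and identifying $S$ to one vertex, keeping parallel edges.

To see (N3), extend a basis of $J[S]$ to a basis of $J$ and split it into five forests. Each forest contains a spanning tree of $S$, so it contracts to a forest. Conversely, five forests of $J/S$ combine with five spanning trees of $J[S]$.

We consider partitions of $V(G)$ into two *sides* $X,Y$. A set is *monochromatic* if it lies within one side. Define
$$\Phi(X,Y)=\mu(G[X])+\mu(G[Y])+\#\{\text{monochromatic large cliques}\}.$$
A partition is *optimal* if it minimizes $\Phi$.

For any vertex $v$ and either side $X$, write $N_X(v)=N(v)\cap X$ and $d_X(v)=|N_X(v)|$. Let $\kappa_X(v)$ be the number of 12-cliques in $N_X(v)$, and put
$$c_X(v)=\mu(G[X\cup\{v\}])-\mu(G[X\setminus\{v\}]),\qquad t_X(v)=c_X(v)+\kappa_X(v).$$
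Moving $v$ from $X$ to $Y$ changes $\Phi$ by $t_Y(v)-t_X(v)$.

By (N2) and (N3), if $v$ has $m$ neighbors in a packed induced subgraph of $G[X\setminus\{v\}]$, then $c_X(v)\ge m-5$. Together with (N1), this gives
$$\begin{aligned}d_X(v)\le11&\ \Longrightarrow\ t_X(v)\le6,\\ d_X(v)\le12&\ \Longrightarrow\ t_X(v)\le8,\text{ with equality iff }N_X(v)\text{ is a 12-clique.}\end{aligned}\tag{1}$$
Every vertex has at most 12 neighbors on some side. So in an optimal partition, every $v\in X$ satisfies
$$t_X(v)\le\min\{8,\,t_Y(v)\}.\tag{2}$$

In an optimal partition, call $v\in X$ *heavy* if $c_X(v)\ge8$. Its *hub* is $T(v)=N_Y(v)$. All definitions and statements apply equally with the sides exchanged.

**Lemma 4.** *Let $(X,Y)$ be optimal.*

* (a) *A heavy vertex $v\in X$ has $d_X(v)=13$ and lies in no monochromatic large clique. Its hub is a 12-clique, and moving $v$ gives an optimal partition.*
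* (b) *Let $v$ lie in a large clique $Q\subseteq X$. Then $t_X(v)=8$, and $v$ has at most one neighbor in $X\setminus Q$. If $v$ is unlinked, it has no such neighbor, and moving it gives an optimal partition with no new monochromatic large clique.*
* (c) *Two heavy vertices on the same side that lie in a common large clique have the same hub.*

*Proof.* (a) By (N1), $d_X(v)\ge13$, so $d_Y(v)\le12$. Now (1) and (2) give $c_X(v)=t_X(v)=t_Y(v)=8$. The assertions follow.

(b) We have $t_X(v)\ge7+1$. So $t_Y(v)\ge t_X(v)=8$, and $d_Y(v)\in\{12,13\}$. This proves the first assertion. If $v$ is unlinked, then $\kappa_Y(v)=0$. Hence $d_Y(v)=13$ and $t_Y(v)=8$, which proves the second.

(c) Let $x,x'\in X$ be heavy vertices in a large clique $C$, with hubs $T\ne T'$. By (a), $C\cap Y$ is a nonempty subset of $T\cap T'$. A vertex of $T\setminus T'$ is not adjacent to $x'$, and a vertex of $T'\setminus T$ is not adjacent to $x$. So the union of the cliques $T\cup\{x\}$ and $T'\cup\{x'\}$ has two disjoint non-edges. By Lemma 3(a), $|T\cap T'|\le3$. A vertex of $C\cap Y$ then has at least 20 neighbors in $T\cup T'$ and at least 10 in $C\cap X$, which is impossible. ∎

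## 5. Choosing the partition

This section proves the following.

**Proposition 5.** *There is an optimal partition with no monochromatic large clique in which two unlinked heavy vertices on the same side are adjacent if and only if they have the same hub.*

Fix an optimal partition $P_0$. A *run* is a finite sequence of moves of single vertices that starts at $P_0$, ends at an optimal partition, and satisfies two conditions:

1. No linked vertex moves twice.
2. For each move of a vertex $v$, the following holds just before or just after the move: $v$ lies in a monochromatic large clique $C$ and has at most one neighbor on its side outside $C$.

A run is *maximal* if it moves as many linked vertices as possible. We may extend a maximal run by moving an unlinked vertex as in Lemma 4(a) or 4(b), and the result is again a maximal run.

**Lemma 6.** *Let $Q$ be a large clique with at least two linked vertices. If a side contains at least eight vertices of $Q$ at some time during a run, then it does so throughout the run.*

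*Proof.* Otherwise some move of a vertex $v\in Q$ changes this number from 8 to 7 or from 7 to 8. Both before and after that move, each side contains at least five vertices of $Q$. So the clique $C$ of condition 2 has $|Q\cap C|\ge4$ and $|Q\setminus C|\ge5$. This contradicts Lemma 3(c). ∎

**Lemma 7.** *At the end of a maximal run, each monochromatic large clique contains at most five linked vertices.*

*Proof.* Let the run end at $(X,Y)$, and suppose a large clique $Q\subseteq X$ contains six linked vertices. By Lemma 6, at most five vertices of $Q$ started on the other side. So some linked $w\in Q$ has not moved. If $t_Y(w)=8$, then moving $w$ contradicts maximality, by Lemma 4(b).

Hence $t_Y(w)\ge9$. Since $d_Y(w)\le13$, it follows that $N_Y(w)=R\cup\{z\}$, where $R$ is a 12-clique and $z\notin R$. Move $w$, and call the resulting partition $(X',Y')$. Its potential exceeds the minimum by $t_Y(w)-8$. Put $Q'=R\cup\{w\}$.

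We claim that at least five vertices $u\in R$ satisfy
$$t_{Y'}(u)\ge t_Y(w).\tag{3}$$

*Case 1: $\kappa_Y(w)\ge2$.* Then $z$ has at least 11 neighbors $u\in R$. For each of them, exchanging $u$ and $w$ is an automorphism of $G[Q'\cup\{z\}]$, so $\kappa_{Y'}(u)\ge\kappa_Y(w)$. Also, $(Q'\cup\{z\})\setminus\{u\}$ induces a packed graph on 13 neighbors of $u$. So $c_{Y'}(u)\ge8\ge c_Y(w)$, and (3) holds.

*Case 2: $\kappa_Y(w)=1$.* Then $c_Y(w)=8$ and $t_Y(w)=9$. Let $J=G[Y']/Q'$. For $v\in Q'$, let $E_v$ be the set of edges from $v$ to $Y'\setminus Q'$. Applying (N3) to $Q'$ and to $Q'\setminus\{v\}$ gives
$$c_{Y'}(v)=7+\mu(J)-\mu(J-E_v).$$
Taking $v=w$ shows that $wz$ lies in a circuit of $J$. By (N1), this circuit has at least five further edges at the contracted vertex. The end $u\in R$ of any such edge has $c_{Y'}(u)\ge8$, so it satisfies (3).

These ends are distinct. Indeed, if such a vertex $u$ had $|E_u|\ge2$, then $d_{X'}(u)\le11$. By (1), moving $u$ would lower the potential by at least 3, taking it below the minimum. This proves the claim.

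Let $u\in R$ satisfy (3). By (1), $d_{Y'}(u)\ge13$, so $d_{X'}(u)\le12$ and $t_{X'}(u)\le8$. Moving $u$ therefore lowers the potential by at least $t_Y(w)-8$. Equality must hold, so the result is optimal and $N_{X'}(u)$ is a 12-clique. Thus $u$ is linked, and its move satisfies condition 2.

In particular, Lemma 6 applies to $Q'$. At most five vertices of $Q'$ started on side $X$, and one of them is $w$. So at most four linked vertices of $R$ have moved, and we can choose $u$ satisfying (3) that has not moved. Moving $w$ and then $u$ contradicts maximality. ∎

*Proof of Proposition 5.* Take a maximal run. While there is a monochromatic large clique, move one of its unlinked vertices. By Lemmas 7 and 4(b), this leads to an optimal partition with no monochromatic large clique.

A *conflict* is a pair of unlinked heavy vertices on the same side that are adjacent with different hubs, or nonadjacent with the same hub. We remove the conflicts in $Y$ in one *phase*. A vertex is *fresh* if it has not moved during this phase. While some conflict in $Y$ contains a fresh vertex $x$, perform the following step:

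> Move $x$ to $X$, making $Q=T(x)\cup\{x\}$ monochromatic. Then move a fresh unlinked vertex $w\in Q$ to $Y$.

By Lemma 4, each step extends the maximal run and ends with no monochromatic large clique.

We check that $w$ exists. If $Q$ has no linked vertex, then any fresh vertex of $Q$ will do. There is one, since otherwise $Q$ lay in $Y$ at the start of the phase.

Now suppose $Q$ contains a linked vertex $p$. Then $p$ has been in $X$ throughout the phase. Suppose at least six vertices of $Q$ have moved in the phase, and let $v$ be the sixth from last. Just after $v$ moved, $Q$ had eight vertices in $X$ and five in $Y$. At that time $C=N_X(v)\cup\{v\}$ was a large clique containing those eight vertices, including $p$. This contradicts Lemma 3(c). So $Q$ has at most five non-fresh vertices and, by Lemma 7, at most five linked vertices. Again $w$ exists.

Each vertex moves at most once in the phase, so the phase ends. Suppose a conflict $\{w,w'\}$ remains in $Y$. Both of its vertices have moved. Say $w$ moved first, in a step with entering vertex $x$ and clique $Q$. At that time $w'$ was in $X$.

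* If $w$ and $w'$ are adjacent, then $w'\in Q$ by Lemma 4(b). So they have the same hub, by Lemma 4(c).
* Suppose $w$ and $w'$ have the same hub. This hub contains $x$, which is still in $X$ and is adjacent to $w$. So $w'$ is adjacent to $x$, which gives $w'\in Q$. Hence $w$ and $w'$ are adjacent.

So no conflict remains in $Y$.

Now perform a second phase with the sides exchanged, with all vertices fresh again. It removes the conflicts in $X$. Consider one of its steps, in which $x$ enters $Y$, a large clique $Q\subseteq Y$ forms, and $w\in Q$ leaves. Neither $x$ nor $w$ has a neighbor in $Y\setminus Q$. So the step changes $G[Y]$ only by renaming $w$ as $x$, and it does not change $N_X(y)$ for any $y\in Y\setminus Q$.

No vertex of $Q$ is heavy in $Y$ before or after the step. Otherwise, by (N2), it would also be heavy while $Q$ is monochromatic, contrary to Lemma 4(a). Hence the heavy vertices of $Y$ and their hubs are unchanged, and no conflict appears in $Y$. ∎

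## 6. Coloring the sides

Fix a partition $(X,Y)$ as in Proposition 5. Since $G$ is not 24-colorable, we may assume that $G[Y]$ is not 12-colorable. Let $H$ be a critical induced subgraph of $G[Y]$ with $\chi(H)=13$. Then $\omega(H)\le12$, and $H$ is 12-edge-connected.

**Lemma 8.** *Every vertex of $H$ has degree 12 or 13 in $H$, and those of degree 13 are heavy.*

*Proof.* A partition of $V(H)$ into $m\ge2$ parts has at least $6m$ crossing edges, and $6m-7\ge5(m-1)$. So $H$ remains packed after any seven edges at a vertex $v$ are deleted. By (N2), $c_Y(v)\ge\mu(H)-\mu(H-v)\ge7$. Then (1) and (2) give $d_X(v)\ge12$, so $d_H(v)\le13$.

Suppose $d_H(v)=13$. A partition of $V(H-v)$ into $m\ge2$ parts has at least $(12m-13)/2\ge5(m-1)$ crossing edges. So $H-v$ is packed, and $c_Y(v)\ge8$. ∎

Call a vertex of $H$ *low* if its degree in $H$ is 12, and *high* if it is 13. A *low component* is a component of the subgraph induced by the low vertices. Partition the high vertices into *classes* according to their hubs. A *cross edge* is an edge joining two different classes. Let
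$$\ell=\#\text{low vertices},\quad h=\#\text{high vertices},\quad q=\#\text{low components},\quad b=\#\text{cross edges}.$$

**Lemma 9.** *Let $w$ be a linked high vertex with class $Z$. Then $|Z|\le4$, at most one cross edge is incident with $w$, and $N_H(w)$ contains a clique $\Lambda_w$ of ten low vertices.*

*Proof.* Let $Q_1\cap Q_2=\{w\}$ with $Q_1,Q_2$ large. By Lemma 4(c), all high vertices of $Q_1\cup Q_2$ lie in $Z$. So at most one cross edge is incident with $w$.

Put $T=T(w)$. We may assume $|T\cap Q_2|\le6$. The clique $M=T\cup(Z\cap Q_2)$ contains $w$ and satisfies $|M\cup Q_2|\ge19$. By Lemma 3(a) and (b), $|M\cap Q_2|\le3$.

We have $Q_2\cap X\subseteq T$, and all 13 neighbors of $w$ in $Y$ belong to $H$. So $Q_2\setminus M$ consists of at least ten low vertices.

Finally, $Q_2$ is not monochromatic, so it contains a vertex of $T$. That vertex has at least $11+|Z|+10$ neighbors. Hence $|Z|\le4$. ∎

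By Lemma 9 and Proposition 5, every class of size at least five is a clique. So every class has at most 12 vertices. Every cross edge has a linked end, which lies in a class of size at most four, and there are at least $b$ linked high vertices. Also $q\ge1$: otherwise there would be no cross edges, and the connected graph $H$ would be a single class.

Let $\Lambda$ be the union of the cliques $\Lambda_w$. No vertex belongs to $\Lambda_w$ for three different $w$. Indeed, such a vertex would have exactly nine low neighbors, so the three cliques would coincide. That clique together with the three vertices $w$ would define an edge cut of size between 3 and 9, which is impossible. Hence $|\Lambda|\ge5b$.

Each vertex of $\Lambda$ has at most three high neighbors. Therefore
$$\#\{\text{edges between low and high vertices}\}\le12\ell-9|\Lambda|\le12\ell-45b.\tag{4}$$

Write $a^+=\max\{a,0\}$.

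**Lemma 10.** $\displaystyle\sum_Z(|Z|-4)^+\le q+b-1$, *where the sum is over all classes.*

*Proof.* Let $Z^\circ$ be the set of vertices of $Z$ incident with no cross edge, and put $a_Z=(|Z^\circ|-4)^+$. Each cross edge has at most one end in a class of size at least five. So it suffices to show $\sum_Za_Z<q$. Suppose instead that $\sum_Za_Z\ge q$. We will 12-color $H$.

**Step 1: reserving four vertices in some classes.** For a family $I$ of classes with $a_Z>0$, let $\mathcal N(I)$ be the set of low components that have a neighbor in $Z^\circ$ for some $Z\in I$. Choose a minimal nonempty $I$ with
$$|\mathcal N(I)|\le\sum_{Z\in I}a_Z.$$
Such a family exists because $\sum_Z a_Z\ge q\ge1$.

For nonempty $\mathcal S\subseteq\mathcal N(I)$, let $I'$ consist of the $Z\in I$ such that $Z^\circ$ has a neighbor in a member of $\mathcal S$. Then $|\mathcal S|\le\sum_{Z\in I'}a_Z$. Otherwise $I\setminus I'$ would be nonempty and would contradict the minimality of $I$.

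By Hall's theorem, we can assign each component in $\mathcal N(I)$ to an adjacent set $Z^\circ$ with $Z\in I$, so that $Z^\circ$ receives at most $a_Z$ components. For each component, mark one of its neighbors in its assigned set. For each $Z\in I$, choose a set $\Gamma_Z\subseteq Z^\circ$ of four unmarked vertices. The sets $\Gamma_Z$ are cliques, and there are no edges between them.

By criticality, we can 12-color all of $H$ except the sets $Z^\circ$ with $Z\in I$ and the components in $\mathcal N(I)$. We extend this coloring one vertex at a time, leaving the sets $\Gamma_Z$ until last.

**Step 2: an invariant.** Fix $\Gamma=\Gamma_Z$. Each $x\in\Gamma$ has ten neighbors in $H-\Gamma$. Let $F(x)$ consist of the uncolored vertices among them, together with the colors of the colored ones. Thus $|F(x)|\le10$. Call $\Gamma$ *safe* if

* (i) the set $D=\bigcap_{x\in\Gamma}F(x)$ has at most eight elements, and
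* (ii) no three vertices of $\Gamma$ have the same set $F(x)$ of size ten.

Initially the colored neighbors of $\Gamma$ are the vertices of $Z\setminus Z^\circ$, and these have distinct colors. By (R2a), any three vertices of $\Gamma$ have at most 21 common neighbors in $G$. The hub and the fourth vertex of $\Gamma$ account for 13 of these. So any three of the sets $F(x)$ share at most eight elements, and $\Gamma$ is initially safe.

*Claim. Suppose $\Gamma$ is safe, and let $y\notin\Gamma$ be an uncolored vertex with $j$ neighbors in $\Gamma$. At most $j$ choices of color for $y$ make $\Gamma$ unsafe, and none does if $j=4$.*

Giving $y$ the color $\gamma$ replaces the element $y$ by $\gamma$ in each set containing it. For $j=0$ or $j=4$, this preserves safety. So let $1\le j\le3$. Write $x,x'$ for neighbors of $y$ in $\Gamma$, and $u,u'$ for non-neighbors. All sets below are taken before $y$ is colored.

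Say that $\gamma$ has *type I* if it violates (i). Then $|D|=8$, and $\gamma\in F(u)\setminus D$ for every non-neighbor $u$. So there are at most two type I colors.

Say that $\gamma$ has *type II* if it violates (ii). The violating triple must contain both a neighbor $x$ and a non-neighbor $u$, and then $F(u)\setminus F(x)=\{\gamma\}$. The two members of the triple of the same kind already have equal sets. If $j=1$ or $j=3$, these are two of the three vertices of that kind, so their common set is uniquely determined. In those cases there is at most one type II color. This settles $j=3$.

Let $j=1$. Two type I colors would force the three non-neighbors to have the same set of size ten, so there is at most one. A type I color lies in $F(u)\setminus F(x)$ for every $u$. So it equals the type II color, if both exist.

Let $j=2$. We may assume there is a type II color.

* Suppose $F(x)=F(x')$. There is at most one type II color for each of $u,u'$. A type I color lies in both $F(u)\setminus F(x)$ and $F(u')\setminus F(x)$, so it also has type II.
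* Otherwise $F(u)=F(u')$. There is at most one type II color for each of $x,x'$. Colors of both types lie in $F(u)\setminus D$, which has at most two elements if a type I color exists.

This proves the claim.

**Step 3: completing the coloring.** Root each component in $\mathcal N(I)$ at a vertex adjacent to its marked vertex. Color its vertices in order of nonincreasing distance from the root. When a vertex $y$ is colored, it has an uncolored neighbor outside $\bigcup_{Z\in I}\Gamma_Z$. Since $d_H(y)=12$, the claim shows that properness and safety together exclude at most 11 colors. So $y$ can be colored keeping every $\Gamma_Z$ safe.

Next color each $y\in Z^\circ\setminus\Gamma_Z$, for $Z\in I$. Such a vertex is adjacent to all of $\Gamma_Z$ and to no other $\Gamma_{Z'}$. It has at most nine colored neighbors, and by the claim every color preserves safety.

Now each $F(x)$ is a set of at most ten colors, so each vertex of $\Gamma_Z$ has at least two available colors. By (ii), any three vertices of $\Gamma_Z$ have at least three available colors in total. By (i), all four have at least four in total. Hall's theorem colors each $\Gamma_Z$. This 12-colors $H$, a contradiction. ∎

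## 7. Proof of Theorem 1

We derive four incompatible inequalities.

For $1\le s\le12$ we have $10s\le12(s-4)^++s(14-s)$. This is clear for $s\le4$, and for $s\ge4$ it says $(s-4)(12-s)\ge0$. At least $s(14-s)$ edges of $H$ leave a class of size $s$. Summing over the classes and using Lemma 10 and (4) gives
$$10h\le12(q+b-1)+(12\ell-45b)+2b,$$
that is,
$$10h\le12q+12\ell-31b-12.\tag{A}$$

An edge-minimal 13-chromatic subgraph of $H$ spans $H$. It has maximum degree at most 13 and is not $K_{13}$, so it is not 13-Ore. By (R4), $12(12\ell+13h)\ge154(\ell+h)-106$, that is,
$$5\ell\le h+53.\tag{B}$$

Choose one vertex from each low component. These vertices form an independent set incident with $12q$ edges. If $12q\ge\ell+2h$, then (R5) with $f\equiv12$ gives a nonempty induced subgraph $H'$ to which every 12-coloring of $H-H'$ extends. This contradicts criticality. Hence
$$12q\le\ell+2h-1.\tag{C}$$

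By Brooks' theorem, $\Delta(H)=13$. By (R3), $H$ contains a clique of eight high vertices. None of them is linked, because a linked high vertex has at most three high neighbors. By Proposition 5, they lie in one class. Lemma 10 now gives
$$q+b\ge5.\tag{D}$$

In the combination $11\,(\mathrm A)+34\,(\mathrm B)+38\,(\mathrm C)$, the terms in $h$ and $\ell$ cancel, leaving
$$324(q+b)+17b\le1632.$$
Together with (D), this forces $b=0$ and $q=5$. Then (A) reads $10h\le12\ell+48$. Combining it with (B) gives $38\ell\le578$, so $\ell\le15$. Combining it with (C) gives $17\ell\ge257$, so $\ell\ge16$.

This contradiction shows that $\mathcal C_{25}=\emptyset$, which proves Theorem 1. ∎

For Corollary 2, if $\chi(G)\ge\Delta(G)\ge25$, then Theorem 1 gives $\chi(G)=\omega(G)$. A critical graph with this property is complete.
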